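\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}

\newcommand{\shO}{\mathscr{O}}
\newcommand{\Dmod}{\mathscr{D}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frm}{\mathfrak{m}}
\newcommand{\AAA}{\mathbf{A}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
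\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\mexp}{\widetilde{\alpha}}
\newcommand{\hk}{\widehat{k}}
\newcommand{\DB}{\underline{\Omega}}
\newcommand{\IC}{\mathrm{IC}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Minimal exponents of arbitrary subvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the minimal exponent $\mexp(Z)$ of a reduced subscheme $Z$ of pure codimension $r$ in a smooth complex variety, defined via the Bernstein-Sato polynomial of its ideal. The main result is that if $\mexp(Z)>2r+3$, then $Z$ is a local complete intersection. We also show that $\mexp(Z)>r$ if and only if $Z$ is Mather-Jacobian canonical, and that the inequality $\mexp(Z)>r+k$ determines the Hodge filtration on local cohomology up to level $k$ and implies that $Z$ has $k$-rational singularities.
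\end{abstract}

\maketitle

\section{Introduction}

Let $Z$ be a nonempty reduced closed subscheme of pure codimension $r\geq 1$ in a smooth complex variety $X$, and let $\fra$ be its ideal. Budur, Musta\c{t}\u{a} and Saito \cite{BMS} attached to $\fra$ a Bernstein-Sato polynomial $b_{\fra}(s)$, whose roots are negative rational numbers. Near a smooth point of $Z$ this polynomial is $s+r$. The \emph{minimal exponent} $\mexp(Z)$ is the smallest $\alpha$ such that $-\alpha$ is a root of $b_{\fra}(s)/(s+r)$, and is infinite if there is no such root. This definition was put forward for arbitrary $Z$ by Musta\c{t}\u{a} and Popa \cite[Remark~5.5]{MP1}, as a companion to their generic minimal exponent. They expected it to be related to the Hodge filtration on the local cohomology sheaves $\cH^q_Z(\shO_X)$.

When $Z$ is a local complete intersection, this expectation has been confirmed by work of Chen, Dirks, Musta\c{t}\u{a}, Olano and Popa \cite{MP2,CDMO,CDM,Dirks}. In that case $\mexp(Z)\geq r+k$ if and only if $Z$ has $k$-Du Bois singularities, and $\mexp(Z)>r+k$ if and only if $Z$ has $k$-rational singularities. Both conditions can be read off the Hodge and weight filtrations on $\cH^r_Z(\shO_X)$; see \cite{DOR2} for recent developments. The proofs use throughout that $\fra$ is locally generated by $r$ elements, and we know of no comparable results for other subvarieties.

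The purpose of this paper is to treat the general case. Our main result says that once the minimal exponent is large, the complete intersection property is automatic.

\begin{introtheorem}\label{thmA}
If $\mexp(Z)>2r+3$, then $Z$ is a local complete intersection.
\end{introtheorem}

No assumption is made on the dimension of $Z$, its singular locus, or the number of its equations. The bound is optimal up to a factor of $2$: for every $r\geq 3$ there are varieties with $\mexp(Z)=r+2$ that are not local complete intersections (Example~\ref{ex_det}).

The theorem is a local result in the direction of Hartshorne's conjecture on varieties of small codimension \cite{Hartshorne}. Its closest predecessor is a theorem of Bertram, Ein and Lazarsfeld \cite{BEL}: a smooth subvariety of codimension $r$ in $\PP^{n-1}$, cut out by forms of degree $D$, is a complete intersection if $n/D>2r$. To compare the two bounds, recall that $n/D$ is the minimal exponent of the cone over a smooth complete intersection of forms of degree $D\geq 2$ (see \cite{CDMO}).

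The proof goes through birational geometry. Let $E$ be a prime divisor on a resolution $\pi\colon Y\to Z$. Over the discrete valuation ring $\shO_{Y,E}$, let
\begin{itemize}
\item $\hk_E$ be the length of the cokernel of $\pi^*\Omega_Z\to\Omega_Y$,
\item $j_E$ be the length of the torsion of $\pi^*\Omega_Z$, and
\item $\epsilon_E$ be the smallest $e\geq 0$ such that the $e$th power of the maximal ideal kills this torsion.
\end{itemize}
Thus $\hk_E$ is the Mather discrepancy, $j_E$ is the order of the Jacobian ideal of $Z$ along $E$, and $\epsilon_E\leq j_E\leq r\epsilon_E$. Following de Fernex and Docampo \cite{dFD} and Ishii \cite{Ishii}, one calls $Z$ \emph{Mather-Jacobian canonical} if $\hk_E\geq j_E$ for all $E$. After some preparation in Section~\ref{sec_spec}, we prove the following in Section~\ref{sec_disc}.

\begin{introtheorem}\label{thmB}
If $k\geq 0$ is an integer and $\mexp(Z)>r+k$, then
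$$\hk_E-j_E\geq k\,\epsilon_E\quad\text{for every prime divisor $E$ over $Z$}.$$
For $k=0$ the converse holds: $\mexp(Z)>r$ if and only if $Z$ is Mather-Jacobian canonical.
\end{introtheorem}

A local complete intersection is Mather-Jacobian canonical precisely when it has rational singularities. The last assertion therefore extends to every $Z$ the criterion of Saito for hypersurfaces \cite{Saito-B} and its version for complete intersections \cite[Theorem~4]{BMS}.

In Section~\ref{sec_hodge} we obtain the expected connection with local cohomology. We write $\fra^{(p)}$ for the symbolic powers of $\fra$, and index the Hodge filtration as in \cite{MP2}.

\begin{introtheorem}\label{thmC}
If $k\geq 0$ is an integer and $\mexp(Z)>r+k$, then the following hold:
\begin{enumerate}
\item[i)] $\shO_X/\fra^{(p+1)}$ is Cohen-Macaulay for $0\leq p\leq k$.
\item[ii)] $F_p\cH^r_Z(\shO_X)=\{u\mid \fra^{p+1}u=0\}$ for $0\leq p\leq k$.
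\item[iii)] $F_k\cH^q_Z(\shO_X)=0$ for all $q>r$.
\item[iv)] $Z$ has $k$-Du Bois and $k$-rational singularities.
\end{enumerate}
\end{introtheorem}

The notions in iv) are meant in the strict sense of \cite{FL}, which involves the K\"ahler differentials themselves.

Section~\ref{sec_lci} contains the second half of the proof of Theorem~\ref{thmA}. This is an intrinsic criterion, in which the codimension does not appear.

\begin{introtheorem}\label{thmD}
Let $Z$ be a reduced equidimensional scheme of finite type over $\CC$. If
$$\hk_E\geq 2j_E+3\epsilon_E\quad\text{for every prime divisor $E$ over $Z$},$$
for instance if $\hk_E\geq 5j_E$ for every $E$, then $Z$ is a local complete intersection.
\end{introtheorem}

Theorem~\ref{thmA} follows by combining this with Theorem~\ref{thmB} for $k=r+3$. The idea behind the two steps is as follows. Under the deformation to the normal cone, the delta function of the graph of a set of generators of $\fra$ has an expansion in powers of the deformation parameter. Over the smooth locus of $Z$, the symbol of the $k$th coefficient is the identity of the $k$th symmetric power of the normal bundle. When $\mexp(Z)>r+k$, Hodge theory shows that this symbol has no poles on a resolution, and this gives Theorems~\ref{thmB} and~\ref{thmC}. If the discrepancies are large enough, vanishing theorems then produce a connection on the conormal bundle which is regular on the resolution. Such a connection forces the conormal bundle to be free near the singular points.

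We end with examples and open questions in Section~\ref{sec_ex}.

\section{Specialization to the normal cone}\label{sec_spec}

In this section we translate a lower bound for $\mexp(Z)$ into the existence of a section of a pure Hodge module. We use freely Saito's theory \cite{Saito-MHP,Saito-MHM}.

All the theorems are local, so we assume that $X$ is affine and $\fra=(f_1,\ldots,f_m)$. We put $n=\dim X$ and $d=n-r$. Let $\iota\colon Z^\circ\hookrightarrow Z$ be the smooth locus, let $X^\circ=X\smallsetminus Z_{\rm sing}$, and let $N$ be the normal bundle of $Z^\circ$ in $X^\circ$. Symmetric powers are denoted by $S^p$. We work with left $\Dmod$-modules. The intersection cohomology module of a reduced equidimensional subscheme $C$ of a smooth variety is denoted by $\IC_C$, and its Hodge filtration is indexed so that the first nonzero piece is $F_0$.

Let $X'=X\times\AAA^m$, with coordinates $t_1,\ldots,t_m$ on the second factor. The direct image of $\shO_X$ under the graph embedding of $(f_1,\ldots,f_m)$ is
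$$B=\bigoplus_{\beta\in\mathbf{N}^m}\shO_X\,\partial_t^\beta\delta,\quad\text{with}\quad F_pB=\bigoplus_{|\beta|\leq p}\shO_X\,\partial_t^\beta\delta.$$
We recall some facts from \cite[\S1, \S2]{BMS}. Let $V^\bullet B$ be the $V$-filtration along $t=0$, and let $s=-\sum_i\partial_{t_i}t_i$. The operator $s+\lambda$ is nilpotent on $\gr_V^\lambda B$, and $\delta\in V^{>0}B$. If $G^i=V^i\Dmod_{X'}\cdot\delta$, then $b_\fra(s)$ is the monic generator of the ideal of those $b(s)$ with $b(s)\delta\in G^1$. Moreover, we have $b_\fra(s+i)G^i\subseteq G^{i+1}$ for all $i$, and $V^\lambda B\subseteq G^1$ for $\lambda\gg0$.

The coefficients mentioned in the Introduction are, up to scalars, the classes of $\delta_0=\delta$ and
$$\delta_k:=(s+r)(s+r+1)\cdots(s+r+k-1)\,\delta\in F_kB.$$

\begin{lemma}\label{lem_delta}
If $\mexp(Z)>r+k$, then $\delta_k\in V^{r+k}B$ and $(s+r+k)\delta_k\in V^{>r+k}B$. Conversely, if $(s+r)\delta\in V^{>r}B$, then $\mexp(Z)>r$.
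\end{lemma}

\begin{proof}
We have
$$\prod_{i=0}^{r+k-1}b_\fra(s+i)\,\delta\in G^{r+k}\subseteq V^{>r+k}B.$$
By hypothesis, the left-hand side can be written as $c(s)\delta_{k+1}$, where all roots of $c$ are smaller than $-(r+k)$. Such a polynomial acts invertibly on $\gr_V^\lambda B$ for $\lambda\leq r+k$, hence $\delta_{k+1}=(s+r+k)\delta_k$ lies in $V^{>r+k}B$. Since $s+r+k$ acts invertibly on $\gr_V^\lambda B$ for $\lambda<r+k$, we also get $\delta_k\in V^{r+k}B$.

If $(s+r)\delta\in V^{>r}B$, then there is a polynomial $c$, with all roots smaller than $-r$, such that $c(s)(s+r)\delta\in G^1$. Hence $b_\fra(s)/(s+r)$ divides $c(s)$.
\end{proof}

Consider now
$$M=\bigoplus_{i\in\mathbf{Z}}\gr_V^iB,\quad\text{with}\quad F_pM=\bigoplus_{i\in\mathbf{Z}}F_p\gr_V^iB,$$
as a filtered module over $\gr_V\Dmod_{X'}\simeq\Dmod_{X'}$. This is the unipotent part of the Verdier specialization of $B$. In other words, it is the module of unipotent nearby cycles along $u=0$ of the pull-back of $B$ by
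$$X'\times(\AAA^1\smallsetminus\{0\})\to X',\quad (x,t,u)\mapsto(x,ut);$$
see \cite[2.30]{Saito-MHM}, \cite[\S1.3]{BMS} and \cite{CD}. The pull-back is pure of weight $n+1$. Therefore $(M,F)$ underlies a mixed Hodge module, whose weight filtration is the monodromy filtration centered at $n$. Up to a nonzero constant, the logarithm of the monodromy acts on $\gr_V^iB$ as $s+i$. Its kernel
$$K=\bigoplus_{i\in\mathbf{Z}}\ker\big(s+i\colon\gr_V^iB\to\gr_V^iB\big),$$
with the induced filtration $F$, thus underlies a mixed Hodge module of weights $\leq n$.

We next describe $M$ over $X^\circ$. Let $C^\circ=\Spec\Sym N^*$ be the total space of $N$, embedded in $X^\circ\times\AAA^m$ via $t_i\mapsto f_i$, and let $C$ be its closure in $X'$. The line bundle $\omega_{C^\circ/X'}$ is the pull-back of $\omega_{Z^\circ/X}\otimes\det N^*$, so it is trivialized by the adjunction formula. Over $X^\circ$ we may therefore identify $\gr^F_p\IC_C$ with $S^pN_{C^\circ/X'}$. Note that $N_{C^\circ/X'}$ maps onto the pull-back of $N$, which has a tautological section $\tau$.

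\begin{lemma}\label{lem_model}
Over $X^\circ$ we have $\delta\in V^rB$, and there is an isomorphism of filtered $\Dmod$-modules $M\simeq\IC_C$ that takes the class $[\delta]\in\gr_V^rB$ to $1\in\shO_{C^\circ}=F_0\IC_C$. Moreover, over $X^\circ$ the following hold:
\begin{enumerate}
\item[i)] For a function $h$ and $p\geq0$, we have $h\delta\in V^{r+p}B$ if and only if $h\in\fra^p$. In this case $[h\delta]\in\gr_V^{r+p}B$ corresponds to the image of $h$ in $\fra^p/\fra^{p+1}=S^pN^*\subseteq\shO_{C^\circ}$.
\item[ii)] We have $\delta_k\in V^{r+k}B$, and the symbol of $[\delta_k]\in F_kM$ maps to $\pm\tau^k$ in the pull-back of $S^kN$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near a point of $Z^\circ$, after reordering the $f_i$, there are coordinates $x_1,\ldots,x_n$ with $x_i=f_i$ for $i\leq r$ and $\fra=(x_1,\ldots,x_r)$. Write $f_l=\sum_{i\leq r}c_{li}x_i$ for $l>r$, and replace $t_l$ by $t_l-\sum_ic_{li}t_i$. This preserves $\delta$, $s$, the filtrations, and the projection to $X$. We may thus assume that $f_l=0$ for $l>r$. Then $\delta$ is annihilated by
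$$t_i-x_i\ \text{ and }\ \partial_{x_i}+\partial_{t_i}\quad(i\leq r),\qquad t_l\ \text{ and }\ \partial_{x_l}\quad(l>r).$$
If $\theta=\sum_{i\leq r}t_i\partial_{t_i}$, it follows that
\begin{equation}\label{eq_taylor}
\delta_k=(-1)^k\theta(\theta-1)\cdots(\theta-k+1)\delta=\sum_{\beta\in\mathbf{N}^r,\,|\beta|=k}\frac{k!}{\beta!}\,t^\beta\partial_x^\beta\delta.
\end{equation}
In particular $(s+r)\delta\in G^1$, and the uniqueness of the $V$-filtration gives $V^\lambda B=G^{\lceil\lambda\rceil-r}$.

Therefore $M$ is generated by $[\delta]$, which is nonzero along $Z^\circ$ and is annihilated by $x_i,\partial_{t_i}$ for $i\leq r$ and by $t_l,\partial_{x_l}$ for $l>r$. These are the relations defining the simple module $\IC_C$ with its generator $1$. We obtain local isomorphisms taking $[\delta]$ to $1$, and they glue by uniqueness. A Hodge module with this underlying $\Dmod$-module is constant of rank one on $C^\circ$, so the two Hodge filtrations agree up to a shift. There is no shift, since $F_{-1}M=0$ and $[\delta]\in F_0M$. Finally, i) follows from $x^\beta\delta=t^\beta\delta$ for $\beta\in\mathbf{N}^r$, and ii) follows from (\ref{eq_taylor}).
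\end{proof}

\begin{proposition}\label{prop_quotient}
There is a morphism of filtered $\Dmod_{X'}$-modules $K\to\IC_C$ which is surjective on every $F_p$, and which restricts over $X^\circ$ to the isomorphism in Lemma~\ref{lem_model}.
\end{proposition}

\begin{proof}
Over $X^\circ$ the module $M$ is locally simple, hence $K=M$ there, and this is pure of weight $n$. By the decomposition by strict support, $\IC_C$ is a direct summand of $\gr^W_nK$. Since $K=W_nK$, we get a surjection $K\to\IC_C$. It is surjective on each $F_p$ because morphisms of mixed Hodge modules are strict. After rescaling it on each component of $C$, it has the required restriction over $X^\circ$.
\end{proof}

\section{Minimal exponent and discrepancies}\label{sec_disc}

We now pass to a resolution and prove Theorem~\ref{thmB}. The passage relies on the following form of Saito's direct image and decomposition theorems \cite[2.3.7, 5.3.1]{Saito-MHP}. For a morphism $\rho\colon W\to P$ of smooth varieties, let $\cS_p(\rho)$ be the $p$th symmetric power of the complex $T_W\to\rho^*T_P$, that is,
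$$\cS_p(\rho)=\big[\textstyle\bigwedge^pT_W\to\cdots\to T_W\otimes S^{p-1}\rho^*T_P\to S^p\rho^*T_P\big],$$
placed in degrees $-p,\ldots,0$. If $\rho$ is projective and maps $W$ birationally onto its image $\Gamma$, then
\begin{equation}\label{eq_direct}
\RR\rho_*\big(\omega_{W/P}\otimes\cS_p(\rho)\big)\simeq\gr^F_p\rho_+\shO_W\simeq\gr^F_p\IC_\Gamma\oplus T_p
\end{equation}
in the derived category of $P$. The complex $T_p$ vanishes on every open subset of $P$ over which $\rho$ is a closed embedding.

Fix a projective resolution $\pi\colon Y\to Z$ which is an isomorphism over $Z^\circ$, and such that the surjections $\shO_{Z^\circ}^m\to N^*$ and $T_X|_{Z^\circ}\to N$ extend to surjections of vector bundles
$$\shO_Y^m\to\cA\quad\text{and}\quad\pi^*T_X\to\cQ.$$
We also write $\pi$ for the map $Y\to X$. Both $\cA$ and $\cQ$ are globally generated of rank $r$, and $\cA$ is the quotient of $\pi^*(\fra/\fra^2)$ by its torsion. Differentiation gives inclusions $\cA\subseteq\cQ^*\subseteq\pi^*\Omega_X$, and $\cQ^*/\cA$ is the torsion of $\pi^*\Omega_Z$. Hence, along a prime divisor $E$ on $Y$, the determinant of $\cA\to\cQ^*$ vanishes to order $j_E$, while the inverse map has a pole of order $\epsilon_E$. The line bundle
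$$\cL=\omega_{Y/X}\otimes\det\cA$$
is trivialized over $Z^\circ$ by adjunction. The corresponding rational section has order $\hk_E-j_E$ along $E$, since $\det(\pi^*\Omega_X/\cQ^*)\to\omega_Y$ vanishes to order $\hk_E$.

It follows that the condition
\begin{equation}\label{eq_cond}
\hk_E-j_E\geq k\,\epsilon_E\quad\text{for every prime divisor $E$ over $Z$}
\end{equation}
holds if and only if the identity of $S^kN^*$ extends to a morphism $S^k\cQ^*\to\cL\otimes S^k\cA$. It is enough to consider the divisors on $Y$ here: on a higher model $\cA$ and $\cQ$ are replaced by their pull-backs, and $\cL$ by a line bundle containing its pull-back.

We will use the fact that if $\cG$ is a globally generated vector bundle on $Y$, then
\begin{equation}\label{eq_GR}
R^i\pi_*(\omega_Y\otimes\det\cG\otimes S^p\cG)=0\quad\text{for all}\quad i>0,\ p\geq0.
\end{equation}
This is Grauert-Riemenschneider vanishing for $\Spec\Sym\cG\subseteq Y\times\AAA^l$, which is projective and birational over its image in the affine variety $X\times\AAA^l$.

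Finally, let $W=\Spec\Sym\cA\subseteq Y\times\AAA^m$, with its maps $q\colon W\to Y$ and $\rho\colon W\to X'$. Then $\rho$ is a resolution of $C$, it is an isomorphism over $C^\circ$, and $\omega_{W/X'}=q^*\cL$. We first use Proposition~\ref{prop_quotient} to lift sections.

\begin{proposition}\label{prop_lift}
For every global section $\eta$ of $\cL\otimes S^p\cA$ there is $h\in\fra^{(p)}$ whose image in $S^pN^*$ is $\eta|_{Z^\circ}$, and such that $(s+r+p)h\delta\in V^{>r+p}B$.
\end{proposition}

\begin{proof}
We view $\eta$ as a section of $\omega_{W/X'}$, and hence, by (\ref{eq_direct}), of $F_0\IC_C$. Since $X'$ is affine, it lifts to a global section of $F_0K$. The component of degree $r+p$ of this lift has the form $[h\delta]$, with $h\delta\in V^{r+p}B$, and is killed by $s+r+p$. By Lemma~\ref{lem_model}i), over $X^\circ$ the function $h$ lies in $\fra^p$ and has image $\eta$.
\end{proof}

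From now on we put $N_p=\iota_*S^pN^*$.

\begin{corollary}\label{cor_normal}
If (\ref{eq_cond}) holds for some $k\geq0$, then $Z$ is normal, and for $0\leq p\leq k$ we have
$$\pi_*S^p\cQ^*=\pi_*(\cL\otimes S^p\cA)=\fra^{(p)}/\fra^{(p+1)}=N_p.$$
\end{corollary}

\begin{proof}
Each of these sheaves is contained in the next one, by the hypothesis and by Proposition~\ref{prop_lift}. For $p=0$ this gives $\pi_*\shO_Y\subseteq\shO_Z$, so $Z$ is normal. A section of $N_p$ therefore extends to a section of $S^p\Omega_X|_Z$. Its pull-back to $Y$ lies generically in the subbundle $S^p\cQ^*$, hence it lies in it everywhere.
\end{proof}

The normality of Mather-Jacobian canonical singularities is known from \cite{dFD,Ishii}. The next proposition is the main point of this section.

\begin{proposition}\label{prop_key}
If $\mexp(Z)>r+k$, then there is a morphism
$$\sigma_k\colon\cS_k(\pi)^\vee\to\cL\otimes S^k\cA$$
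in the derived category of $Y$, whose restriction to $Z^\circ$ is the identity of $S^kN^*$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem_delta}, the class of $\delta_k$ in $\gr_V^{r+k}B$ is a global section of $F_kK$. Consider its image in $\gr^F_k\IC_C$, given by Proposition~\ref{prop_quotient}. Via (\ref{eq_direct}), this defines an element of $\mathbf{H}^0\big(W,q^*\cL\otimes\cS_k(\rho)\big)$. The differentials of $q$ and of the projection $X'\to X$ induce a morphism of complexes $\cS_k(\rho)\to q^*\cS_k(\pi)$. We thus get an element of
$$\mathbf{H}^0\big(W,q^*(\cL\otimes\cS_k(\pi))\big)=\bigoplus_{p\geq0}\mathbf{H}^0\big(Y,\cL\otimes S^p\cA\otimes\cS_k(\pi)\big).$$
Its component for $p=k$ is a morphism $\cS_k(\pi)^\vee\to\cL\otimes S^k\cA$. Over $Z^\circ$ the complex $\cS_k(\pi)$ is a resolution of $S^kN$. By Lemma~\ref{lem_model}ii), our morphism restricts there to $\pm\tau^k\in S^kN^*\otimes S^kN$, which is a nonzero constant multiple of the identity. We rescale it to get $\sigma_k$.
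\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The composition $T_Y\to\pi^*T_X\to\cQ$ is zero, so there is a morphism of complexes $\cS_k(\pi)\to S^k\cQ$. If $\mexp(Z)>r+k$, then composing its dual with $\sigma_k$ gives
\begin{equation}\label{eq_comp}
S^k\cQ^*\longrightarrow\cS_k(\pi)^\vee\longrightarrow\cL\otimes S^k\cA.
\end{equation}
This is a morphism of sheaves extending the identity of $S^kN^*$, hence (\ref{eq_cond}) holds.

Suppose conversely that $Z$ is Mather-Jacobian canonical, so that $1\in\shO_{Z^\circ}$ extends to a section of $\cL$. Proposition~\ref{prop_lift} gives a function $h$, equal to $1$ on $Z$, such that $(s+r)h\delta\in V^{>r}B$. On the open set $\{h\neq0\}$, which contains $Z$, we get $(s+r)\delta\in V^{>r}B$. Lemma~\ref{lem_delta} now gives $\mexp(Z)>r$.
\end{proof}

\section{Hodge filtration on local cohomology}\label{sec_hodge}

In this section we prove Theorem~\ref{thmC}, using the factorization in (\ref{eq_comp}). The method is modeled on the splitting argument of Kov\'acs for rational singularities \cite{Kovacs1}.

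Let $O_p\subseteq\cH^r_Z(\shO_X)$ be the subsheaf annihilated by $\fra^{p+1}$. Recall from \cite{MP2} that $\IC_Z$ is a filtered submodule of $\cH^r_Z(\shO_X)$, and that over $X^\circ$ we have $F_p\IC_Z=F_p\cH^r_Z(\shO_X)=O_p$. Since $Z_{\rm sing}$ has codimension $>r$ in $X$, no nonzero section of $\cH^r_Z(\shO_X)$ is supported on it. It follows that a section lies in $O_p$ as soon as it does so over $X^\circ$. In particular,
\begin{equation}\label{eq_order}
F_p\IC_Z\subseteq F_p\cH^r_Z(\shO_X)\subseteq O_p,
\end{equation}
and $O_p/O_{p-1}$ is a torsion-free $\shO_Z$-module. We write $\DD=\RR\mathcal{H}om_{\shO_X}(-,\shO_X)[r]$.

\begin{proposition}\label{prop_CM}
If $\mexp(Z)>r+k$ and $0\leq p\leq k$, then $N_p$ is a maximal Cohen-Macaulay $\shO_Z$-module, $\gr^F_p\IC_Z\simeq\DD N_p$, and $F_p\IC_Z=O_p$.
\end{proposition}

\begin{proof}
We apply $\RR\pi_*$ to (\ref{eq_comp}), with $p$ in place of $k$. By (\ref{eq_GR}) and Corollary~\ref{cor_normal}, we obtain a factorization of the identity
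$$N_p=\pi_*S^p\cQ^*\longrightarrow\RR\pi_*\cS_p(\pi)^\vee\longrightarrow\RR\pi_*(\cL\otimes S^p\cA)=N_p.$$
By Grothendieck duality and (\ref{eq_direct}), the middle term is $\DD(\gr^F_p\IC_Z)\oplus\DD T_p$. An endomorphism of $N_p$ that factors through $\DD T_p$ vanishes on $Z^\circ$, hence it is zero. Thus $N_p$ is a direct summand of $\DD(\gr^F_p\IC_Z)$, and dualizing gives
$$\gr^F_p\IC_Z\simeq\DD N_p\oplus T'_p,$$
with $T'_p$ supported on $Z_{\rm sing}$. In particular $\DD N_p$ is a sheaf, so both $N_p$ and $\DD N_p$ are maximal Cohen-Macaulay.

We prove the remaining assertions by induction on $p$. If $F_{p-1}\IC_Z=O_{p-1}$ (both are zero when $p=0$), then $\gr^F_p\IC_Z$ is a subsheaf of $O_p/O_{p-1}$. It is therefore torsion-free, and $T'_p=0$. Being maximal Cohen-Macaulay on the normal scheme $Z$, it is reflexive. Since it agrees with the torsion-free sheaf $O_p/O_{p-1}$ on $Z^\circ$, the two are equal.
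\end{proof}

For the rest of the proof we recall some facts about the Du Bois complexes $\DB^p_Z$ and their analogues $I\DB^p_Z$, the shifted graded pieces of the de Rham complex of $\IC_Z$. Put $\DD_Z=\DD(-)\otimes\omega_X$. There are canonical morphisms
$$\Omega_Z^p\longrightarrow\DB_Z^p\longrightarrow I\DB_Z^p\simeq\DD_Z(I\DB_Z^{d-p})\longrightarrow\DD_Z(\DB_Z^{d-p}),$$
which are isomorphisms on $Z^\circ$. By definition, $Z$ is \emph{$k$-Du Bois} if the first one is an isomorphism for all $p\leq k$, and \emph{$k$-rational} if the whole composition is. The complex $I\DB^p_Z$ is a direct summand of $\RR\pi_*\Omega_Y^p$ by the decomposition theorem, and $\cH^0\DB^p_Z$ is torsion-free by \cite{HJ}. We also need two more recent results, which are used only for assertions iii) and iv) of Theorem~\ref{thmC}.

\begin{enumerate}
\item[(a)] (Kov\'acs \cite[Theorem~1.1]{Kovacs2}.) If $\DB^{i}_Z$ is concentrated in degree $0$ for all $i<p$, then $\DD_Z(\DB^p_Z)\to\DD_Z(\cH^0\DB^p_Z)$ is injective on cohomology sheaves.
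\item[(b)] (Park-Popa \cite{PP}, Dirks-Olano-Raychaudhury \cite{DOR1}.) If $\DB^p_Z\to I\DB^p_Z$ is an isomorphism for all $p\leq k$, then $F_k\cH^q_Z(\shO_X)=0$ for $q>r$, and $\DB^p_Z\to\DD_Z(\DB^{d-p}_Z)$ is an isomorphism for all $p\leq k$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thmC}]
By Corollary~\ref{cor_normal}, the sheaf $\shO_X/\fra^{(p+1)}$ has a filtration with quotients $N_0,\ldots,N_p$. Hence i) and ii) follow from Proposition~\ref{prop_CM} and (\ref{eq_order}).

Let $p\leq k$. By definition, $I\DB^{d-p}_Z$ is the complex
$$\Omega_X^{n-p}\otimes\gr^F_0\IC_Z\to\cdots\to\Omega_X^n\otimes\gr^F_p\IC_Z,$$
placed in degrees $0,\ldots,p$. Its terms are maximal Cohen-Macaulay, so we may dualize term by term. We see that $I\DB^p_Z$ is represented by a complex
$$N_p\to\cdots\to N_1\otimes\Omega_X^{p-1}\to\shO_Z\otimes\Omega_X^p,$$
placed in degrees $-p,\ldots,0$. Up to sign, the last map takes $f\otimes\eta$ to $df\wedge\eta$, because it does so on $Z^\circ$. Since $\fra\to N_1$ is surjective when $p\geq1$, the cohomology in degree $0$ is $\Omega^p_Z$. On the other hand, a direct summand of $\RR\pi_*\Omega^p_Y$ has no cohomology in negative degrees, and its $\cH^0$ is torsion-free. We conclude that $I\DB^p_Z\simeq\Omega^p_Z$, and that this sheaf is torsion-free.

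The composition $\Omega_Z^p\to\DB^p_Z\to I\DB^p_Z\simeq\Omega^p_Z$ is then an endomorphism of a torsion-free sheaf, invertible on $Z^\circ$. As $Z$ is normal, its characteristic polynomial has regular coefficients and invertible constant term. It is therefore an automorphism. Since $\cH^0\DB^p_Z$ is torsion-free, it follows that $\Omega^p_Z=\cH^0\DB^p_Z$ and that $\Omega^p_Z\to\DB^p_Z$ has a left inverse. The morphism in (a) is thus surjective on cohomology. By induction on $p$ and (a), it is an isomorphism. We have shown that
$$\Omega^p_Z\simeq\DB^p_Z\simeq I\DB^p_Z\quad\text{for all}\quad p\leq k,$$
via the canonical morphisms. Together with (b), this gives iii) and iv).
\end{proof}

\section{Complete intersections}\label{sec_lci}

In this section we prove Theorems~\ref{thmD} and~\ref{thmA}. We begin with a relative version of the Le Potier-Sommese vanishing theorem.

\begin{lemma}\label{lem_LP}
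If $\cG_1$ and $\cG_2$ are globally generated vector bundles of rank $r$ on $Y$, and $1\leq a,b\leq r$, then
$$R^i\pi_*\big(\omega_Y\otimes\textstyle\bigwedge^a\cG_1\otimes\bigwedge^b\cG_2\big)=0\quad\text{for}\quad i>2r-a-b.$$
\end{lemma}

\begin{proof}
After compactifying and resolving the two maps to Grassmannians, we may assume that $Y$ and $Z$ are projective. Put $\cG=\bigwedge^a\cG_1\otimes\bigwedge^b\cG_2$. By Serre vanishing and the Leray spectral sequence, it is enough to show that $H^i(Y,\omega_Y\otimes\cG\otimes L)=0$ for $i>2r-a-b$, whenever $L$ is nef and big. For $L$ ample this is the Le Potier-Sommese theorem, in the form given in \cite[Proposition~1.7]{EL}.

In general, passing to a higher smooth model does not change these groups. We may thus assume that $L-\Delta$ is ample for a $\mathbf{Q}$-divisor $\Delta$ with simple normal crossing support and coefficients in $[0,1)$. By Kawamata's covering lemma \cite[Theorem~1-1-1]{KMM}, there is a finite map $g\colon Y'\to Y$, with $Y'$ smooth, such that $L'=g^*(L-\Delta)$ is integral and $\omega_Y\otimes L$ is a direct summand of $g_*(\omega_{Y'}\otimes L')$. The assertion follows from the ample case on $Y'$.
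\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}]
Suppose that $Z$ is not a local complete intersection, and let $x$ be a generic point of the closed set where this property fails. Embed an affine neighborhood of $x$ in a smooth affine variety $X$, with ideal $\fra$. Let $(R,\frm)$ be the local ring $\shO_{X,x}$, and let $I=\fra R$. An element of $I\smallsetminus\frm^2$ defines a hypersurface which is smooth near $x$. After replacing $X$ by such hypersurfaces repeatedly, we may assume that $I\subseteq\frm^2$. We use the notation of the previous sections for this embedding. Note that its codimension $r$ is at least $2$.

Let $c=\dim R/I$ and let $U$ be the punctured spectrum of $R/I$. By the choice of $x$, the sheaf $I/I^2$ is locally free on $U$; we denote it again by $N^*$. The hypothesis implies (\ref{eq_cond}) for $k=1$. By Corollary~\ref{cor_normal}, $Z$ is normal, hence $c\geq2$, and
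\begin{equation}\label{eq_gen}
H^0(U,N^*)=(N_1)_x\quad\text{is generated by}\quad f_1,\ldots,f_m.
\end{equation}

\medskip
\noindent\emph{Step 1. We have $c>2r+3$.}
Let $E$ be a prime divisor with center $\overline{\{x\}}$ on the normalized blow-up of $Z$ along $\overline{\{x\}}$. Let $a=\ord_E(\frm)$, and choose $y_1\in\frm$ of order $a$. Since the normalization is finite, we can choose $z_1,\ldots,z_{d-c}\in R$ and $y_2,\ldots,y_c\in\frm$ such that the $z_i$ and the $y_i/y_1$, for $i\geq 2$, restrict to a transcendence basis of $\CC(E)$. If $dz=dz_1\wedge\cdots\wedge dz_{d-c}$, then
$$dz\wedge dy_1\wedge\cdots\wedge dy_c=y_1^{c-1}\,dz\wedge dy_1\wedge d(y_2/y_1)\wedge\cdots\wedge d(y_c/y_1)$$
vanishes to order exactly $ac-1$ along $E$. Hence $\hk_E\leq ac-1$. On the other hand, the partial derivatives of the $f_i$ lie in $\frm$, so $j_E\geq ra$ and $\epsilon_E\geq a$. The hypothesis gives $ac-1\geq(2r+3)a$.

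\medskip
\noindent\emph{Step 2. If $\cT$ is one of the bundles}
$$N\otimes N^*,\qquad N^*\otimes N^*,\qquad N\otimes\textstyle\bigwedge^2N^*,$$
\emph{then $H^1(U,\cT)=H^2(U,\cT)=0$.}
We consider two extensions of $\cT$ from $Z^\circ$ to $Y$. The bundle $\cT^+$ is obtained by replacing $N$ by $\cQ$ and $N^*$ by $\cA$. The bundle $\cT^-$ is obtained by replacing $N$ by $\cA^*$ and $N^*$ by $\cQ^*$. There are at most three tensor factors, so the identity of $\cT$ gives a rational map from $\cT^-$ to $\cT^+$ with a pole of order at most $3\epsilon_E$ along each $E$. The line bundle
$$\cP=\cL\otimes\det\cA\otimes\det\cQ$$
is canonically trivial on $Z^\circ$, and the corresponding rational section has order $\hk_E-2j_E$ along $E$. By hypothesis, the identity of $\cT$ therefore extends to a morphism $\cT^-\to\cP\otimes\cT^+$.

If $\cG=\cQ\oplus\cA\oplus\cA$, then $\cP=\omega_{Y/X}\otimes\det\cG$, and $\cT^+$ is a direct summand of $S^2\cG$ or $S^3\cG$. By (\ref{eq_GR}), the sheaf $\cP\otimes\cT^+$ has no higher direct images. Since $\cT^-$ is a subbundle of a trivial bundle, we see as in the proof of Corollary~\ref{cor_normal} that $\pi_*\cT^-=\iota_*\cT$. The composition
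$$\iota_*\cT\longrightarrow\RR\pi_*\cT^-\longrightarrow\pi_*(\cP\otimes\cT^+)\longrightarrow\iota_*\cT$$
is the identity, hence $\iota_*\cT$ is a direct summand of $\RR\pi_*\cT^-$.

For $i\geq1$, the group $H^i(U,\cT)=H^{i+1}_\frm\big((\iota_*\cT)_x\big)$ is thus a direct summand of $H^{i+1}_\frm\big((\RR\pi_*\cT^-)_x\big)$. By local and Grothendieck duality, the latter is the Matlis dual of the stalk at $x$ of
$$R^{c-i-1}\pi_*\big(\omega_Y\otimes(\cT^-)^*\big).$$
Now $(\cT^-)^*$ is $\cA\otimes\cQ$, $\cQ\otimes\cQ$, or $\cA\otimes\bigwedge^2\cQ$. If $i\leq2$, then $c-i-1>2r$ by Step~1, and this sheaf vanishes by Lemma~\ref{lem_LP}.

\medskip
\noindent\emph{Step 3. The bundle $N^*$ on $U$ has a connection.}
We first extend $N^*$ to the first infinitesimal neighborhood of $U$; the obstruction is the class studied by Arinkin and C\u{a}ld\u{a}raru \cite{AC}. Let $\shO'$ be the sheaf on $U$ associated to $R/I^2$. Consider pairs $(\cV,\psi)$, where $\cV$ is a locally free $\shO'$-module of rank $r$ and $\psi\colon\cV\to I/I^3$ is surjective. For such a pair we have $\cV/I\cV\simeq N^*$, and
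$$\ker\psi=\ker(N^*\otimes N^*\to S^2N^*)=\textstyle\bigwedge^2N^*.$$
Such pairs exist locally on $U$, any two are locally isomorphic, and the sheaf of automorphisms of each is canonically $N\otimes\bigwedge^2N^*$. The obstruction to gluing local pairs therefore lies in $H^2(U,N\otimes\bigwedge^2N^*)$, which is zero. We fix a pair $(\cV,\psi)$ on $U$.

Since $d(I^2)\subseteq I\Omega_X$, it makes sense to consider the $\CC$-linear maps $\nabla\colon\cV\to N^*\otimes\Omega_X$ that satisfy $\nabla(hv)=h\nabla v+\overline{v}\otimes dh$ for $h\in\shO'$, where $\overline v$ is the image of $v$ in $N^*$. These exist locally, and form a torsor under $N\otimes N^*\otimes\Omega_X$. As $\Omega_{X,x}$ is free and $H^1(U,N\otimes N^*)=0$, there is such a map on $U$. It takes $I\cV$ into $N^*\otimes dI$, so it induces a connection $\nabla\colon N^*\to N^*\otimes\Omega_Z$ on $U$.

\medskip
\noindent\emph{Step 4. The bundle $N^*$ on $U$ is generated by $r$ of the $f_i$.}
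On $U$ we have the exact sequence
$$0\to N^*\otimes N^*\to N^*\otimes\Omega_X\to N^*\otimes\Omega_Z\to0.$$
Since $H^1(U,N^*\otimes N^*)=0$, each $\nabla f_i$ lifts to $H^0(U,N^*)\otimes\Omega_{X,x}$. By (\ref{eq_gen}), we can write
$$\nabla f_i=\sum_{l=1}^mf_l\otimes\eta_{il},$$
and after shrinking $X$ around $x$ the $\eta_{il}$ are regular $1$-forms on $X$. We view $\nabla$ as a rational connection on $\cA$. The $f_i$ generate $\cA$, so the formula shows that this connection is regular on all of $Y$.

It follows that $\det\cA$ has degree $0$ on every complete curve in $Y$. The map from $Y$ to a Grassmannian given by $\shO_Y^m\to\cA$ is thus constant on the fibers of $\pi$, which are connected. Since $Z$ is normal, this map factors through $Z$. We obtain a locally free quotient of $\shO_Z^m$ which agrees with $N^*$ on $Z^\circ$, hence also on $U$. After reordering, $f_1,\ldots,f_r$ give a basis of its stalk at $x$.

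\medskip
\noindent\emph{Step 5. Conclusion.}
Let $J=(f_1,\ldots,f_r)\subseteq I$. By Step~4 and Nakayama's lemma, $J$ and $I$ agree at every point of $U$. An irreducible component of $V(J)$ not contained in $V(I)$ would have dimension at least $c$, and would meet $V(I)$ only at the closed point. As $R$ is regular of dimension $c+r$, this would give $2c\leq c+r$, contradicting Step~1. Therefore $V(J)=V(I)$ as sets, and $f_1,\ldots,f_r$ is a regular sequence. The ideal $I/J$ of the Cohen-Macaulay ring $R/J$ is supported at the closed point, so it is zero. Hence $Z$ is a complete intersection at $x$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Theorem~\ref{thmB}, with $k=r+3$, gives
$$\hk_E-j_E\geq(r+3)\epsilon_E\geq j_E+3\epsilon_E$$
for every prime divisor $E$ over $Z$. We conclude by Theorem~\ref{thmD}.
\end{proof}

Combining Theorem~\ref{thmA} with the results of \cite{CDM,Dirks} recalled in the Introduction, we get a geometric description of all subvarieties with large minimal exponent.

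\begin{corollary}
If $k\geq r+3$ is an integer, then $\mexp(Z)>r+k$ if and only if $Z$ is a local complete intersection with $k$-rational singularities.
\end{corollary}

\section{Examples}\label{sec_ex}

We collect a few examples that indicate the range of the theorems.

\begin{example}[Minors and Pfaffians]\label{ex_det}
By \cite{LRWW}, the ideal of maximal minors of a generic $2\times(r+1)$ matrix has Bernstein-Sato polynomial $(s+r)(s+r+1)$. For $r\geq2$ it defines a variety of codimension $r$, with $\mexp(Z)=r+1$, which is not a local complete intersection.

By the same paper, the ideal of $2l\times2l$ Pfaffians of a generic skew-symmetric matrix of size $2l+1$, with $l\geq2$, has Bernstein-Sato polynomial $(s+3)(s+5)\cdots(s+2l+1)$. Here $r=3$ and $\mexp(Z)=5$. Theorem~\ref{thmC} applies with $k=1$, although $Z$ is not a local complete intersection. The difference $\mexp(Z)-r$ does not depend on the embedding, by \cite[Theorem~2.5]{BMS}. We thus get such examples with $\mexp(Z)=r+2$ for every $r\geq3$.
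\end{example}

\begin{example}[No converse to Theorem~\ref{thmC}]
Let $Z\subseteq\AAA^4$ be the cone over the twisted cubic. It has rational singularities, so the conclusions of Theorem~\ref{thmC} hold for $k=0$. However, the exceptional divisor of the blow-up of the vertex has $\hk_E=1$ and $j_E=2$. By Theorem~\ref{thmB}, we have $\mexp(Z)\leq r$.
\end{example}

\begin{example}[Cones]
Let $Z$ be the cone over a smooth connected variety $P\subseteq\PP^{n-1}$ of codimension $r$, cut out scheme-theoretically by forms of degree at most $D$. Let $E$ be a prime divisor over $Z$, along which the ideal of the vertex has order $a$. Computing on the blow-up of the vertex, we find that $\hk_E\geq a\dim P$ and $\epsilon_E\leq a(D-1)$. The hypothesis of Theorem~\ref{thmD} thus holds if $\dim P\geq(2r+3)(D-1)$, a bound of the same order as the one in \cite{BEL}.

For $D=2$ the optimal condition is $\dim P>2r$, by a theorem of Ionescu and Russo \cite{IR}. The borderline examples are the Grassmannian of lines in $\PP^4$ and the spinor tenfold. Their cones satisfy $\hk_E\geq2j_E$ for all $E$, hence the term $3\epsilon_E$ in Theorem~\ref{thmD} cannot be omitted.
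\end{example}

Our arguments leave two points open.

\begin{question}
What is the optimal bound in Theorem~\ref{thmA}? For $r\geq3$ it lies between $r+2$ and $2r+3$.
\end{question}

\begin{question}
Does $\mexp(Z)\geq r+k$ imply that $Z$ has $k$-Du Bois singularities? Theorem~\ref{thmC} does not cover the case of equality.
\end{question}

\begin{thebibliography}{CDMO24}

\bibitem[AC12]{AC} D.~Arinkin and A.~C\u{a}ld\u{a}raru, \emph{When is the self-intersection of a subvariety a fibration?}, Adv. Math. \textbf{231} (2012), 815--842.

\bibitem[BEL91]{BEL} A.~Bertram, L.~Ein, and R.~Lazarsfeld, \emph{Vanishing theorems, a theorem of Severi, and the equations defining projective varieties}, J. Amer. Math. Soc. \textbf{4} (1991), 587--602.

\bibitem[BMS06]{BMS} N.~Budur, M.~Musta\c{t}\u{a}, and M.~Saito, \emph{Bernstein-Sato polynomials of arbitrary varieties}, Compos. Math. \textbf{142} (2006), 779--797.

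\bibitem[CD23]{CD} Q.~Chen and B.~Dirks, \emph{On $V$-filtration, Hodge filtration and Fourier transform}, Selecta Math. (N.S.) \textbf{29} (2023).

\bibitem[CDM24]{CDM} Q.~Chen, B.~Dirks, and M.~Musta\c{t}\u{a}, \emph{The minimal exponent and $k$-rationality for local complete intersections}, J. \'Ec. polytech. Math. \textbf{11} (2024), 849--873.

\bibitem[CDMO24]{CDMO} Q.~Chen, B.~Dirks, M.~Musta\c{t}\u{a}, and S.~Olano, \emph{$V$-filtrations and minimal exponents for local complete intersections}, J. Reine Angew. Math. \textbf{811} (2024), 219--256.

\bibitem[dFD14]{dFD} T.~de Fernex and R.~Docampo, \emph{Jacobian discrepancies and rational singularities}, J. Eur. Math. Soc. \textbf{16} (2014), 165--199.

\bibitem[Dir23]{Dirks} B.~Dirks, \emph{Some applications of microlocalization for local complete intersection subvarieties}, arXiv:2310.15277.

\bibitem[DOR25]{DOR1} B.~Dirks, S.~Olano, and D.~Raychaudhury, \emph{A Hodge theoretic generalization of $\mathbf{Q}$-homology manifolds I: general case}, arXiv:2501.14065.

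\bibitem[DOR26]{DOR2} B.~Dirks, S.~Olano, and D.~Raychaudhury, \emph{A Hodge theoretic generalization of $\mathbf{Q}$-homology manifolds II: local complete intersections}, arXiv:2607.25861.

\bibitem[EL93]{EL} L.~Ein and R.~Lazarsfeld, \emph{Syzygies and Koszul cohomology of smooth projective varieties of arbitrary dimension}, Invent. Math. \textbf{111} (1993), 51--67.

\bibitem[FL24]{FL} R.~Friedman and R.~Laza, \emph{Higher Du Bois and higher rational singularities}, Duke Math. J. \textbf{173} (2024), 1839--1881.

\bibitem[Har74]{Hartshorne} R.~Hartshorne, \emph{Varieties of small codimension in projective space}, Bull. Amer. Math. Soc. \textbf{80} (1974), 1017--1032.

\bibitem[HJ14]{HJ} A.~Huber and C.~J\"order, \emph{Differential forms in the h-topology}, Algebr. Geom. \textbf{1} (2014), 449--478.

\bibitem[IR13]{IR} P.~Ionescu and F.~Russo, \emph{Manifolds covered by lines and the Hartshorne conjecture for quadratic manifolds}, Amer. J. Math. \textbf{135} (2013), 349--360.

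\bibitem[Ish13]{Ishii} S.~Ishii, \emph{Mather discrepancy and the arc spaces}, Ann. Inst. Fourier \textbf{63} (2013), 89--111.

\bibitem[KMM87]{KMM} Y.~Kawamata, K.~Matsuda, and K.~Matsuki, \emph{Introduction to the minimal model problem}, Algebraic geometry, Sendai, 1985, Adv. Stud. Pure Math. \textbf{10} (1987), 283--360.

\bibitem[Kov00]{Kovacs1} S.~Kov\'acs, \emph{A characterization of rational singularities}, Duke Math. J. \textbf{102} (2000), 187--191.

\bibitem[Kov25]{Kovacs2} S.~Kov\'acs, \emph{Complexes of differential forms and singularities: the injectivity theorem}, arXiv:2505.09912.

\bibitem[LRWW17]{LRWW} A.~L\H{o}rincz, C.~Raicu, U.~Walther, and J.~Weyman, \emph{Bernstein-Sato polynomials for maximal minors and sub-maximal Pfaffians}, Adv. Math. \textbf{307} (2017), 224--252.

\bibitem[MP20]{MP1} M.~Musta\c{t}\u{a} and M.~Popa, \emph{Hodge ideals and minimal exponents of ideals}, Rev. Roumaine Math. Pures Appl. \textbf{65} (2020), 327--354.

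\bibitem[MP22]{MP2} M.~Musta\c{t}\u{a} and M.~Popa, \emph{Hodge filtration on local cohomology, Du Bois complex and local cohomological dimension}, Forum Math. Pi \textbf{10} (2022), e22.

\bibitem[PP24]{PP} S.~G.~Park and M.~Popa, \emph{Hodge symmetry and Lefschetz theorems for singular varieties}, arXiv:2410.15638.

\bibitem[Sai88]{Saito-MHP} M.~Saito, \emph{Modules de Hodge polarisables}, Publ. Res. Inst. Math. Sci. \textbf{24} (1988), 849--995.

\bibitem[Sai90]{Saito-MHM} M.~Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. \textbf{26} (1990), 221--333.

\bibitem[Sai93]{Saito-B} M.~Saito, \emph{On $b$-function, spectrum and rational singularity}, Math. Ann. \textbf{295} (1993), 51--74.

\end{thebibliography}

\end{document}
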